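# Nontrivial Coin Flipping: Hidden Martingales and Useless Inverters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether coin flipping that is only barely secure requires one-way functions. Call a protocol $\varepsilon$-secure if no efficient party can force an outcome with probability above $1-\varepsilon$. Berman, Haitner and Tentes proved that $\varepsilon$-secure protocols imply one-way functions for every constant $\varepsilon>0$. They left the case $\varepsilon=1/\mathrm{poly}(n)$ as their main open question.

We settle this question for fully black-box reductions, and the answer is negative. No such reduction exists for any $\varepsilon(n)=o(1)$, so their theorem is the best possible of its kind. More strongly, relative to an oracle $O$, we give a public-coin protocol that is $\varepsilon$-secure against cheaters who hold an $\mathsf{NP}^O$ oracle. For $\varepsilon\ge1/n$, these cheaters may run in time $n^{\Omega(\log 1/\varepsilon)}$. They can invert every function that is efficiently computable from the protocol.

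The protocol is a nest of martingales, each driven by a party whose identity is hidden. To show that the identity stays hidden, we alternate Gaussian interpolation with a shrinkage of the cheater's certificates. The shrinkage can be analyzed on each realization of the oracle separately, and every level of nesting gains a polynomial factor.

## 1 Introduction

Most cryptographic tasks are known to require one-way functions (Impagliazzo and Luby 1989). For coin flipping (Blum 1983), the picture is incomplete. One-way functions give protocols with negligible bias, but the converse is known only for protocols that are secure enough.

**Setup.** Alice and Bob exchange messages and output a common bit, which is uniform when both are honest. A protocol is $\varepsilon$-*secure* if an efficient cheater obtains the outcome it wants with probability at most $1-\varepsilon$. The case $\varepsilon=0$ is trivial, since one party can simply announce the bit. A protocol is *nontrivial* if $\varepsilon\ge1/\mathrm{poly}(n)$, where $n$ is the security parameter.

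Berman, Haitner and Tentes (2018), henceforth BHT, showed that every constant $\varepsilon>0$ implies one-way functions. Their attack inverts the protocol's transcript function and recurses to a depth that grows as $\varepsilon$ shrinks. Each level multiplies the running time by a polynomial. It is natural to ask whether nested protocols make this cost unavoidable. The next example shows that the obvious attempt fails.

**Example 1.** *In a block of $k$ rounds, let the bit at one secret position decide the label of the transcript. The owner of that position controls the block. Nest $d$ blocks, so that each label names the controller of the next block and the last label names the winner. An honest controller keeps control with probability $1/2$ per block, and so wins with probability at least $2^{-d}$ against any opponent.*

*However, two transcripts that differ in one position and have different labels reveal the controller. The first controller therefore has a certificate of only $2^d$ final outcomes. An $\mathsf{NP}$ oracle finds it in time $\mathrm{poly}(k,2^d)$.*

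An inverter is a search oracle, so a hard protocol must hide its controller from an opponent who can search through exponentially many certificates.

**Research questions.** The first question is the one BHT single out as the main problem left open (their Section 1.4).

> *Does every nontrivial coin-flipping protocol imply one-way functions?*

The second concerns the cost of their recursion.

> *How must the running time of an inverter-based attack grow as $\varepsilon$ tends to zero?*

### 1.1 Preview of Our Results

A reduction is *fully black-box* if it uses both the protocol and the inverter only as oracles. The proofs of Haitner and Omri (2014) and of BHT are of this kind. The formal versions of the following statement are Theorems 2 and 3.

**Theorem 1 (Informal).** *For every $\varepsilon(n)=o(1)$, there is no fully black-box construction of one-way functions from $\varepsilon$-secure coin flipping. In particular:*

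- *This holds even for strong, public-coin protocols with guaranteed output.*
- *It holds even if the inverter succeeds on every input, or is replaced by an $\mathsf{NP}$ oracle for circuits that call the protocol.*
- *For $1/n\le\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is an absolute constant, an attack with such an oracle needs time $n^{\Omega(\log 1/\varepsilon)}$.*

Together with BHT, this locates the black-box threshold exactly. Every constant $\varepsilon$ suffices, and no vanishing $\varepsilon$ does.

We do not settle the first question for arbitrary proofs. An unconditional negative answer would produce a secure protocol, and hence prove $\mathsf{PSPACE}\not\subseteq\mathsf{BPP}$. Our theorem also does not cover non-uniform reductions, or arguments that invert a function which itself calls an earlier inverter.

### 1.2 Our Techniques and Contributions

Our argument loosely resembles the primal-dual scheme of AmaniHamedani, Aouad, Işık, Kesselheim and Saberi (2026) for optimal stopping. They bound every online strategy by a dual martingale, and they shrink this certificate repeatedly by a rule that acts on each sample path separately. Each repetition improves the guarantee and adds one layer of nested simulation. Martingales and a pathwise shrinkage also appear in our lower bound. We use none of their theorems.

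**A martingale that the cheater cannot steer.** We replace the secret position of Example 1 by a random walk that takes a small step in every round. Only the controller's bits move the walk. When the controller is honest, the walk is a martingale under every strategy of the opponent. This bounds all cheating strategies at once. The endpoint of the walk chooses the next controller, so each level costs the honest party only a constant factor.

**Pathwise shrinkage of certificates.** A cheater with an $\mathsf{NP}$ oracle computes a list of certificates, each of some size $T$. Changing the controller of a block changes its covariances by only $O(1/k)$. Gaussian interpolation then bounds the cheater's advantage by $O(T^2/k)$. This is useless here, because $T$ can be any polynomial in $k$.

We therefore repeat the interpolation down the levels. Before entering a block, we delete the certificates that are concentrated inside it. The resulting expansion can be bounded for each fixed oracle by a counting argument. It gives an advantage of $T\cdot k^{-\Omega(d)}$, which is the main technical result of the paper.

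### 1.3 Related Literature

**Coin flipping and one-way functions.** One-way functions give negligible bias through commitments (Blum 1983, Naor 1991, Håstad et al. 1999). The converse was proved:

- for negligible bias, by Impagliazzo and Luby (1989);
- for nontrivial constant-round protocols, by Maji, Prabhakaran and Sahai (2010);
- for strong protocols with bias below about $0.207$, by Haitner and Omri (2014);
- for every constant bias below $1/2$, by BHT.

Chakraborty et al. (2026) and Chatterjee, Li and Vasudevan (2026) study the analogous question for weak zero knowledge. We know of no earlier barrier to extending the theorem of BHT.

**Black-box separations.** These originate with Impagliazzo and Rudich (1989). We follow the definitions of Reingold, Trevisan and Vadhan (2004). As in Hsiao and Reyzin (2004), one oracle defines the primitive and a second is given only to the attacker. Maji and Wang (2020) prove a separation in the opposite direction, between one-way functions and optimally fair coin flipping.

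**Query lower bounds.** Zhan, Kimmel and Hassidim (2012) use nested hidden structure, similar to Example 1, against ordinary decision trees. Bounding the effect of small Gaussian covariances by second derivatives is the idea of Raz and Tal (2022). It was recast in terms of stochastic calculus and interpolation by Wu (2022) and by Bansal and Sinha (2021). Our counting argument is modeled on Razborov's (1995) proof of the switching lemma. The step that stops the expansion at concentrated certificates is, to our knowledge, new. Martingale duality goes back to Rogers (2002) and Haugh and Kogan (2004).

## 2 Problem Formulation and Preliminaries

### 2.1 Coin Flipping

The parties share the input $1^n$. When both are honest, they output the same uniform bit. A *cheater* replaces one of them. A protocol is $\varepsilon$-*secure* against a class of cheaters if the following holds for every cheater in the class and every bit $b$: for all large $n$, the honest party outputs $b$ with probability at most $1-\varepsilon(n)$.

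This is *strong* coin flipping with bias $1/2-\varepsilon$. *Weak* coin flipping only stops Alice from forcing $1$ and Bob from forcing $0$. A separation for strong protocols therefore covers weak ones.

**Information access model.** An oracle is a function $O:\{0,1\}^*\to\{0,1\}$. The oracle $\mathrm{SAT}^O$ takes a circuit that may contain $O$-gates and reports whether it accepts some input. An $\mathsf{NP}$-*cheater* is a uniform probabilistic machine with access to $O$ and $\mathrm{SAT}^O$.

**Reductions.** A protocol $\Pi$ is given as an oracle through its next-message and output functions.

**Definition 1.** A *fully black-box construction* of one-way functions from $\varepsilon$-secure coin flipping consists of a deterministic polynomial-time oracle machine $F$ and finitely many probabilistic polynomial-time oracle machines $R_i$. For every protocol $\Pi$ and every $\mathrm{Inv}$ that inverts $F^\Pi$ with non-negligible probability, some $R_i^{\Pi,\mathrm{Inv}}$ must be a cheater that violates the $\varepsilon$-security of $\Pi$.

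**Notation.** We write $\log$ for the base-2 logarithm.

### 2.2 Decision List and Gaussian Preliminaries

A *term* fixes the values of some Boolean variables, and its *width* is the number of variables it fixes. A *decision list* is a finite sequence of terms with labels in $[-1,1]$, ending with the empty term. Its value is the label of the first satisfied term. Its width is the largest width of a term.

The next fact is standard (see Göös et al. 2019), and we prove it in Appendix A. A direct query to $O$ counts as a circuit with one $O$-gate.

**Lemma 1.** *Consider a deterministic algorithm with outputs in $[-1,1]$ that queries $\mathrm{SAT}^O$ adaptively. Suppose that, whatever the answers, its circuits contain at most $T$ $O$-gates in total. Then its output is computed by a decision list of width at most $T$ in the bits of $O$.*

We also use the Gaussian interpolation formula.

**Lemma 2 (cf. Talagrand 2011, Section 1.3).** *Let $U,V$ be independent centered Gaussian vectors, and let $\Gamma(t)$ be the covariance matrix of*
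$$W_t=\sqrt{\tfrac{1+t}2}\,U+\sqrt{\tfrac{1-t}2}\,V .$$
*Let $G$ be bounded, with bounded continuous derivatives up to order two. Then $\mathbb E\,G(W_t)$ is continuous on $[-1,1]$, and on $(-1,1)$,*
$$\frac{d}{dt}\mathbb E\,G(W_t)=\frac12\sum_{i,j}\Gamma'_{ij}(t)\,\mathbb E\,\partial_i\partial_jG(W_t).$$

Finally, a *logistic* variable $\xi$ has density $\varphi(s)=e^{-s}/(1+e^{-s})^2$. It is symmetric, and it satisfies
$$\Pr[\xi<-s]\le e^{-s},\qquad -\varphi'(s)/\varphi(s)=\tanh(s/2).$$

## 3 Hard Protocols

This section proves our main result.

**Theorem 2.** *There are constants $c,\varepsilon_0>0$ and an $n$-round oracle protocol $\Pi$, in which each party sends uniform bits and makes one oracle call, with the following property. For every function $\varepsilon:\mathbb N\to(0,\varepsilon_0]$, there is an oracle $O$ such that $\Pi^O$ is $\varepsilon$-secure against all $\mathsf{NP}$-cheaters that run in time $n^{cL(n)}$, where*
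$$L(n)=\min\{\log(1/\varepsilon(n)),\ \log n\}.$$

Section 3.1 constructs a random game with a hidden controller. Section 3.2 shows that an honest controller wins with noticeable probability. Section 3.3 shows that decision lists cannot identify the controller. Section 3.4 assembles the protocol.

### 3.1 Construction: Nested Hidden Martingales

In each *round*, Alice sends a bit $a$ and then Bob sends a bit $b$. A *block* has $k$ rounds. Its transcript is a *play* $z=((a_1,b_1),\dots,(a_k,b_k))$, and $z_{<i}$ denotes the first $i-1$ rounds.

Consider a tree of height $d$ in which every internal node $v$ has one child $vz$ for each play $z$. A path from the root to a leaf is a transcript of $kd$ rounds. Let $h(v)$ be the height of $v$, so that leaves have height $0$.

Draw the following independent variables:

- standard Gaussians $g_{v,u}$ and $g'_{v,u}$, for every internal node $v$ and every sequence $u$ of fewer than $k$ rounds;
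- a logistic variable $\xi_w$, for every non-root node $w$.

Every internal node $v$ has a *control* $t_v\in[-1,1]$. The control of the root is a parameter $t$. Given $t_v$, the child $w=vz$ receives the *field*
$$\Phi_w=\frac K{\sqrt k}\sum_{i=1}^k\left(\sqrt{\tfrac{1+t_v}2}\;g_{v,z_{<i}}(-1)^{a_i}+\sqrt{\tfrac{1-t_v}2}\;g'_{v,z_{<i}}(-1)^{b_i}\right),\tag{1}$$
where $K$ is a constant fixed in Section 3.2.

Set $y_w=\Phi_w+\xi_w$. If $w$ is internal, its control is $t_w=\max\{-1,\min\{1,y_w\}\}$. If $w$ is a leaf, set $x_w=\mathbb I[y_w>0]$. Alice wins at $w$ if $x_w=1$, and Bob wins otherwise.

The *game* is the vector $x$ of leaf bits. We write $\mathcal G_d(t)$ for its law and $\mathbb E_t$ for expectation when the root has control $t$. At control $1$ only Alice's bits move the field, and at control $-1$ only Bob's do. Intermediate controls let us differentiate.

### 3.2 Analysis of the Honest Party

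For a constant $\beta$ fixed below, call a game of height $d$ *safe for Alice* if uniform bits make her win with probability at least $\beta^d$ against every strategy of Bob. Here the opponent may see the honest bit of a round before choosing his own. Define *safe for Bob* symmetrically. A leaf is safe for its winner.

**Proposition 1.** *There are constants $\beta\in(0,1/2]$, $K$ and $k_0$ such that the following holds for all $k\ge k_0$ and $d\ge1$. A game from $\mathcal G_d(1)$ is safe for Alice with probability at least $1-2^{-k}$. The same holds for $\mathcal G_d(-1)$ and Bob.*

A deterministic strategy of Bob in the first block chooses each $b_i$ as a function of $a_1,\dots,a_i$. There are fewer than $2^{2\cdot2^k}$ such strategies. Each one *reaches* $2^k$ children of the root, one for each sequence of Alice's bits. The next lemma handles all of these strategies together.

**Lemma 3.** *There are constants $\mu>0$ and $\beta\in(0,1/2]$, independent of $K$ and $k$, with the following property. Let $t=1$. With probability at least $1-2\cdot8^{-k}$ over the Gaussians of the root, every deterministic strategy of Bob reaches at least $2\beta\,2^k$ children with field at least $K\mu$.*

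We first derive the proposition from the lemma.

**Proof of Proposition 1.** The two claims are symmetric under exchanging the parties and negating the fields, so we treat Alice. Choose $K$ and $k_0\ge2$ so that
$$\eta:=e^{1-K\mu}+2^{-k_0}\quad\text{satisfies}\quad4\eta\le2^{-3/\beta}.$$

We use induction on $d$. Fix Gaussians at the root for which the conclusion of Lemma 3 holds. The subgames at the children are then independent.

A child with field at least $K\mu$ has $y_w\ge1$, except with probability $e^{1-K\mu}$. Given $y_w\ge1$, it is either a leaf won by Alice or a game from $\mathcal G_{d-1}(1)$. By induction, such a child is unsafe with probability at most $\eta$ overall.

Fix a strategy of Bob, and let $r\ge2\beta2^k$ be the number of such children that it reaches. At least half of them are unsafe with probability at most
$$2^r\eta^{r/2}\le(4\eta)^{\beta2^k}\le2^{-3\cdot2^k}.$$
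Take a union bound over the strategies. Except with probability $2\cdot8^{-k}+2^{-2^k}\le2^{-k}$, every strategy leads to a safe child with probability at least $\beta$. Alice then wins with probability at least $\beta\cdot\beta^{d-1}$. ∎

It remains to prove the lemma.

**Proof of Lemma 3.** Write $g_u$ for the Gaussians of the root. For a play $z$, let
$$Q(z)=\frac1k\sum_{i=1}^kg_{z_{<i}}^2 .$$
Then $kQ(z)$ is chi-square with $k$ degrees of freedom. The Chernoff bound for its tail beyond $sk$ is $(se^{1-s})^{k/2}$. This is at most $2^{-5k}$ both for $s=10^{-4}$ and for $s=12$. There are $4^k$ plays. Hence, with probability at least $1-2\cdot8^{-k}$,
$$10^{-4}\le Q(z)\le12\qquad\text{for every play }z.$$

Fix such Gaussians and any deterministic strategy of Bob. The only remaining randomness is in Alice's bits. Define
$$X_i=\frac1{\sqrt k}\sum_{j\le i}g_{z_{<j}}(-1)^{a_j},\qquad Q_i=\frac1k\sum_{j\le i}g_{z_{<j}}^2 .$$
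The prefix $z_{<j}$ is determined before $a_j$ is drawn. Thus $X_i$ and $X_i^2-Q_i$ are martingales. Since $\cosh s\le e^{s^2/2}$, the processes $\exp(\pm X_i-Q_i/2)$ are supermartingales. For $X=X_k$, this gives
$$\mathbb EX=0,\qquad10^{-4}\le\mathbb EX^2\le12,\qquad\mathbb EX^4\le24\,\mathbb E\cosh X\le24e^6 .$$

By Hölder's inequality,
$$\mathbb E|X|\ge\frac{(\mathbb EX^2)^{3/2}}{(\mathbb EX^4)^{1/2}}\ge\frac{10^{-6}}{\sqrt{24e^6}}=:4\mu .$$
Because $\mathbb EX=0$, the Cauchy–Schwarz inequality yields
$$2\mu\le\mathbb E\max\{X,0\}\le\mu+\sqrt{12\Pr[X\ge\mu]} .$$
Therefore $\Pr[X\ge\mu]\ge\mu^2/12=:2\beta$. The field of the child that is reached equals $KX$, which proves the lemma. ∎

### 3.3 Hiding the Controller via Pathwise Shrinkage

Set
$$\delta=\frac{K^2}k,\qquad q=2^{-(d+3)},\qquad p=\frac{\sqrt\delta}q=\frac{2^{d+3}K}{\sqrt k}.$$

**Proposition 2.** *Every decision list $f$ of width at most $T$ in the leaf bits satisfies*
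$$\big|\mathbb E_1f-\mathbb E_{-1}f\big|\le2Tp^d .$$

We may assume $Tp^d<1$, since otherwise the bound is trivial.

**Intuition.** Differentiating at a node gains a factor $\delta$ and moves the derivative to two of its children. This helps only if few children matter. It must sometimes fail, because $\mathrm{poly}(k)$ queries reveal the control of a low node. However, a term can be concentrated in only a few places. We therefore separate the concentrated terms at each node and continue to differentiate only the rest.

**Shrinking the list.** For a term $C$, let $n_C(v)$ be the number of its variables in the subtree of $v$. We say that $C$ is *heavy at $v$* if
$$n_C(v)\ge p^{-h(v)} .$$
A term is heavy at a leaf exactly when it contains that leaf. No term is heavy at the root, and the empty term is heavy nowhere.

For a set $A$ of nodes, let $f_A$ be the list obtained by deleting every term that is heavy at some node of $A$.

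**Patterns.** A *pattern* $P$ is a set of nodes that is closed under taking ancestors, in which the root has two children and every other node has zero or two. Nodes with two children in $P$ are *forks*, and they form the set $I(P)$. The other nodes are *tips*, and they form the set $J(P)$. A pattern has fewer than $2^{d+1}$ nodes, and exactly $2|I(P)|$ of them differ from the root. Define
$$f_P=\sum_{S\subseteq J(P)}(-1)^{|S|}f_{I(P)\cup S}.\tag{2}$$

The first lemma expands the derivative over patterns. The second bounds the expansion for each fixed game.

**Lemma 4.** *For every $t\in(-1,1)$ there are random variables $\Psi_P$ with $|\Psi_P|\le\delta^{|I(P)|}$ such that*
$$\frac d{dt}\mathbb E_tf=\sum_P\mathbb E_t\big[\Psi_P\,f_P(x)\big].$$

**Lemma 5.** *For every assignment $x$ of the leaf bits,*
$$\sum_P\delta^{|I(P)|}\,|f_P(x)|\le Tp^d .$$

**Proof of Proposition 2.** All expectations in Lemma 4 are under the same measure. We may therefore move the sum inside and apply Lemma 5, which gives $|\frac d{dt}\mathbb E_tf|\le Tp^d$ on $(-1,1)$. The function $\mathbb E_tf$ is continuous on $[-1,1]$, as shown in the proof of Lemma 6(a) below. Integrating completes the proof. ∎

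#### 3.3.1 Proof of Lemma 4

We first compute the covariances of the fields below a node $v$, given $t_v$. By (1), each field has variance $K^2$. Suppose the plays $z\ne z'$ first differ in round $j$. Then the covariance of $\Phi_{vz}$ and $\Phi_{vz'}$ is
$$\frac{K^2}k\left(j-1+\frac{1+t_v}2(-1)^{a_j+a_j'}+\frac{1-t_v}2(-1)^{b_j+b_j'}\right).$$
For distinct siblings $w,w'$, let $\Delta_{ww'}$ be the derivative of their covariance in $t_v$. It is a constant, and $|\Delta_{ww'}|\le\delta$. The variances have derivative zero.

Let $\zeta_w=\tanh(\xi_w/2)$, so that $|\zeta_w|\le1$ and $\mathbb E\zeta_w=0$. The variables *inside* a node $v$ are the Gaussians and logistic variables indexed by $v$ or by its descendants. All other variables are *outside* $v$. The field $\Phi_v$ depends only on variables outside $v$.

**Lemma 6.** *Let $H$ be a real function of the leaf bits. The sums below range over unordered pairs of distinct children.*

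*(a) For $t\in(-1,1)$, with $w,w'$ ranging over the children of the root,*
$$\frac d{dt}\mathbb E_tH=\sum_{\{w,w'\}}\Delta_{ww'}\,\mathbb E_t[\zeta_w\zeta_{w'}H].$$

*(b) Let $v$ be an internal node other than the root, and let $\Psi$ be a bounded function of the variables outside $v$. With $w,w'$ ranging over the children of $v$,*
$$\mathbb E_t[\zeta_v\Psi H]=\sum_{\{w,w'\}}\Delta_{ww'}\,\mathbb E_t\big[\mathbb I[|y_v|<1]\,\zeta_w\zeta_{w'}\Psi H\big].$$

*(c) Let $v$ be a leaf and let $\Psi$ be as in (b). If $H$ does not depend on $x_v$, then $\mathbb E_t[\zeta_v\Psi H]=0$.*

**Proof.** (a) Let $\bar H(y)$ be the conditional expectation of $H$ given the values $y=(y_w)$ at the children of the root. It is bounded and does not depend on $t$. The conditional expectation of $H$ given the fields of these children is
$$G(\Phi)=\int\bar H(y)\prod_w\varphi(y_w-\Phi_w)\,dy .$$
This function is smooth, with bounded derivatives. Since $-\varphi'(s)/\varphi(s)=\tanh(s/2)$,
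$$\partial_w\partial_{w'}G(\Phi)=\mathbb E[\zeta_w\zeta_{w'}H\mid\Phi]\qquad\text{for }w\ne w'.$$
Now apply Lemma 2. The diagonal terms vanish because the variances do not depend on $t$. Lemma 2 also shows that $\mathbb E_tH$ is continuous on $[-1,1]$.

(b) Condition on the variables outside $v$. This fixes $\Phi_v$, $\Psi$ and all leaf bits not below $v$. Let $\gamma(s)$ be the conditional expectation of $H$ when $t_v=s$. Part (a), applied to the subtree of $v$, shows that $\gamma$ is Lipschitz on $[-1,1]$ and gives its derivative. Integrating by parts in $\xi_v$,
$$\mathbb E[\zeta_v\gamma(t_v)]=-\int\varphi'(s)\,\gamma\big(\max\{-1,\min\{1,\Phi_v+s\}\}\big)\,ds=\mathbb E\big[\mathbb I[|y_v|<1]\,\gamma'(t_v)\big].$$
Substitute the formula for $\gamma'$, multiply by $\Psi$, and average over the outside variables.

(c) The product $\Psi H$ does not depend on $\xi_v$, and $\mathbb E\zeta_v=0$. ∎

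We now prove Lemma 4. For a pattern $P$, let $\Delta_u$ denote $\Delta_{ww'}$ for the two children $w,w'$ of the fork $u$. Define
$$\Psi_P=\prod_{u\in I(P)}\Delta_u\prod_{u\in I(P),\,u\ne\mathrm{root}}\mathbb I[|y_u|<1]\prod_{v\in J(P)}\zeta_v .$$
Then $|\Psi_P|\le\delta^{|I(P)|}$.

For a set $U\subseteq J(P)$ of *open* tips, define
$$E(P,U)=\mathbb E_t\Big[\Psi_P\sum_{S\subseteq J(P)\setminus U}(-1)^{|S|}f_{I(P)\cup S}\Big].$$
No term is heavy at the root. So Lemma 6(a) writes $\frac d{dt}\mathbb E_tf$ as the sum of $E(P,J(P))$ over all three-node patterns $P$.

Take the first open tip $v\in U$ in a fixed order of the nodes, and substitute
$$f_A=\big(f_A-f_{A\cup\{v\}}\big)+f_{A\cup\{v\}}$$
throughout $E(P,U)$. The first part gives $E(P,U\setminus\{v\})$.

For the second part, note that $\Psi_P$ equals $\zeta_v$ times a function of the variables outside $v$. This is because no other node of $P$ lies in the subtree of $v$. There are two cases.

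- If $v$ is a leaf, every term containing $v$ has been deleted. The second part vanishes by Lemma 6(c).
- If $v$ is internal, Lemma 6(b) turns $v$ into a fork. The second part becomes
$$\sum_{\{w,w'\}}E\big(P\cup\{w,w'\},\ (U\setminus\{v\})\cup\{w,w'\}\big).$$

Repeat until no tip is open. The process ends, since new open tips have smaller height. Each pattern arises exactly once, because it dictates at each node whether to close the tip or which pair of children to add. Finally, $E(P,\emptyset)=\mathbb E_t[\Psi_Pf_P]$. ∎

#### 3.3.2 Proof of Lemma 5

Fix $x$. Only the terms satisfied by $x$ matter from now on.

For a term $C$, let $M(C)$ be the set of nodes at which $C$ is heavy and which have no heavy proper ancestor. The subtrees of these nodes are disjoint.

Consider a pattern $P$ and a set $S\subseteq J(P)$, and put $A=I(P)\cup S$. The set $A$ is closed under taking ancestors. Hence $C$ is deleted from $f_A$ if and only if $M(C)\cap A\ne\emptyset$.

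*Step 1: a procedure that evaluates $f_A(x)$.* Start with $Y=\{\mathrm{root}\}$ and repeat the following.

1. Let $C$ be the first satisfied term with $M(C)\cap A\cap Y=\emptyset$. It exists because the list ends with the empty term.
2. If $M(C)$ contains no node of $P\setminus Y$, halt.
3. Otherwise let $u$ be the first such node in a fixed order. Record the pair $(u,\mathbb I[u\in A])$, and add $u$ and its ancestors to $Y$.

The set $Y$ grows inside $P$, so the procedure halts. At that point $M(C)\cap A\subseteq Y$, so $M(C)\cap A=\emptyset$ and $C$ is not deleted. Every earlier satisfied term is deleted. Thus $f_A(x)$ is the label of the final term $C$.

Call the pair $(P,S)$ *complete* if the final $Y$ contains every tip of $P$. In that case $Y=P$.

*Step 2: incomplete pairs cancel.* Suppose $(P,S)$ is incomplete, and let $v$ be the first tip outside the final $Y$. The procedure consults $A$ only on nodes of $Y$. Therefore, toggling the membership of $v$ in $S$ leaves the entire run unchanged.

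This pairs the incomplete sets $S$ so that partners have the same value of $f_A(x)$ and opposite signs in (2). Labels lie in $[-1,1]$, so
$$\sum_P\delta^{|I(P)|}|f_P(x)|\le\sum_{(P,S)\text{ complete}}\delta^{|I(P)|}.\tag{3}$$

*Step 3: encoding the complete pairs.* The records made so far determine $Y$. They also determine $A\cap Y$. Indeed, the root and all proper ancestors of recorded nodes are forks and so lie in $A$, and every other node of $Y$ was recorded together with its membership bit.

Hence the past records determine the current term $C$, without knowledge of $P$ or $S$. For a complete pair, the full sequence of records determines $P$ and $S$.

For $u\notin Y$, let $a(u)$ be the lowest ancestor of $u$ in $Y$. Recording $u$ adds $\ell=h(a(u))-h(u)\ge1$ nodes to $Y$. Give this record the weight
$$\delta^{\ell/2}=(pq)^\ell\le q\,p^{\,h(a(u))-h(u)} .$$
A complete run adds $2|I(P)|$ nodes in total. Its weights therefore multiply to $\delta^{|I(P)|}$.

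*Step 4: summing the weights.* Fix the past records, and with them $Y$ and $C$. The next recorded node lies in $M(C)\setminus Y$.

For each such node $u$, we have $p^{-h(u)}\le n_C(u)$. Moreover, $C$ is not heavy at $a(u)$, which is a proper ancestor of $u$. Since the subtrees of the nodes of $M(C)$ are disjoint,
$$\sum_{u\in M(C)\setminus Y}p^{\,h(a(u))-h(u)}\ \le\sum_{\substack{a\in Y\\ C\text{ not heavy at }a}}p^{\,h(a)}\,n_C(a).\tag{4}$$
Each summand on the right is less than $1$, so (4) is at most $|Y|\le2^{d+1}$. At the first step $Y=\{\mathrm{root}\}$, and (4) is at most $Tp^d$.

The membership bit has two possible values. Thus the possible first records have total weight at most $2qTp^d$. After any past records, the possible next records have total weight at most $2q\cdot2^{d+1}=1/2$. The right side of (3) is therefore at most
$$2qTp^d\sum_{i\ge0}2^{-i}=4qTp^d\le Tp^d .\qquad∎$$

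### 3.4 Completing the Proof of Theorem 2

**Parameters.** Let
$$c_1=\frac1{16\log(1/\beta)},\qquad c=\frac{c_1}{32},\qquad\varepsilon_0=2^{-32/c_1}.$$
For each $n$, set
$$k=\lfloor\sqrt n\rfloor,\qquad d=\lfloor c_1L(n)\rfloor,\qquad s=\lceil2\log n\rceil,\qquad T=\lfloor n^{cL(n)}\rfloor .$$

Let $n$ exceed a sufficiently large absolute constant. Then $d\ge32$, $2^d\le n^{1/16}$, $k\ge k_0$ and $s+kd+2\le n$. It follows that $p\le n^{-1/8}$ and $T\le n^{d/16}$. Also $\beta^d\ge\varepsilon(n)^{1/16}$ and $\varepsilon(n)\le1/16$. Hence
$$Tp^d\le n^{-2}\qquad\text{and}\qquad\beta^d/8\ge\varepsilon(n).\tag{5}$$
For the finitely many smaller $n$, the protocol outputs Alice's first bit.

**The protocol.** The parties play $n$ rounds, sending uniform bits. A missing or malformed message counts as $0$.

1. Bob's bits in the first $s$ rounds form an index $j$.
2. Alice's bit in round $s+1$ is a side $\sigma\in\{0,1\}$.
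3. Rounds $s+2,\dots,n-1$ form a string $w$. Alice is the winner if $O(1^n,j,\sigma,w)=1$, and Bob is the winner otherwise.
4. Both parties output the bit that the winner sends in round $n$.

The last step is the usual passage from weak to strong coin flipping (see Chailloux and Kerenidis 2009). For every oracle, honest parties output the same uniform bit.

**The oracle.** Independently for each $n$ and $j$, draw a uniform sign $\tau_j$. Then draw two independent games, one from $\mathcal G_d(\tau_j)$ for side $0$ and one from $\mathcal G_d(-\tau_j)$ for side $1$. Let $O(1^n,j,\sigma,w)$ be the leaf bit of the chosen game at the first $kd$ rounds of $w$. All other values of $O$ are $0$.

We show that a random oracle of this form satisfies the theorem with probability one.

*Step 1: all games are safe.* By Proposition 1, the probability that some game for parameter $n$ is unsafe for its controller is at most $2^{s+1}2^{-k}$. This is summable in $n$. By the Borel–Cantelli lemma, almost surely all games are safe for their controllers once $n$ is large.

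*Step 2: Bob cannot force an outcome.* Whichever index Bob chooses, honest Alice picks the side with control $1$ with probability $1/2$. She then wins with probability at least $\beta^d$. Her final bit differs from Bob's target with probability $1/2$. So Bob fails with probability at least $\beta^d/4$, regardless of his running time.

*Step 3: Alice cannot find her side.* Fix an $\mathsf{NP}$-cheater for Alice. For the analysis, stop it after $T$ steps, with default side $0$. Let $\sigma_j$ be the side it chooses when Bob's index is $j$. The control of the chosen game is
$$\psi_j=\tau_j(-1)^{\sigma_j}.$$
Let $\bar\psi$ be the average of $\psi_j$ over $j$ and over the cheater's coins, with the oracle and the signs fixed. Then $\mathbb E\bar\psi^2=\mathbb E[\psi_j\psi_{j'}]$, where $j,j'$ are independent uniform indices and the two executions use independent coins.

Fix $j\ne j'$. Condition on the coins, on $\tau_{j'}$, and on the whole oracle except the two games at $(n,j)$. Then
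$$\psi_j\psi_{j'}=\tau_jf,\qquad\text{where}\quad f=\tau_{j'}(-1)^{\sigma_j+\sigma_{j'}} .$$
Running the two executions in turn computes $f$ with at most $2T$ $O$-gates in total. By Lemma 1, $f$ is a decision list of width at most $2T$ in the leaf bits of the two games. Substituting constants and identifying repeated variables does not increase the width.

Change the controls of the two games one at a time, and apply Proposition 2 to each change. This gives
$$\big|\mathbb E[\tau_jf]\big|=\tfrac12\big|\mathbb E[f\mid\tau_j=1]-\mathbb E[f\mid\tau_j=-1]\big|\le4Tp^d\le4n^{-2}.$$
Since $\Pr[j=j']\le n^{-2}$, we obtain $\mathbb E\bar\psi^2\le5n^{-2}$. Therefore $\Pr[\bar\psi>1/2]\le20n^{-2}$.

By the Borel–Cantelli lemma, almost surely $\bar\psi\le1/2$ for all large $n$. There are countably many machines, so almost surely this holds for every cheater.

*Completing the proof.* Fix an oracle for which Steps 1 and 3 hold, and let $n$ be large. Since $\bar\psi\le1/2$, a cheating Alice enters a game with control $-1$ with probability at least $1/4$. Honest Bob wins that game with probability at least $\beta^d$. His final bit differs from her target with probability $1/2$.

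So Alice fails with probability at least $\beta^d/8$. By (5) and Step 2, both cheaters fail with probability at least $\varepsilon(n)$. ∎

## 4 Black-Box Reductions

We now derive the separation.

**Theorem 3.** *Let $\varepsilon(n)>0$ tend to zero. There is no fully black-box construction of one-way functions from $\varepsilon$-secure coin flipping, strong or weak.*

**Proof.** Suppose that $F$ and the machines $R_i$ form such a construction. Apply Theorem 2 to $\min\{\varepsilon,\varepsilon_0\}$, which equals $\varepsilon$ for large $n$, and let $O$ be the resulting oracle. Since $L(n)\to\infty$, the protocol $\Pi^O$ is $\varepsilon$-secure against every polynomial-time $\mathsf{NP}$-cheater.

Let $\mathrm{Inv}(1^\ell,y)$ return the lexicographically first $r\in\{0,1\}^\ell$ with $F^{\Pi^O}(r)=y$, and return $\bot$ if there is none. This inverter succeeds on every image.

The protocol is computable in polynomial time with $O$. Thus $F^{\Pi^O}$ on inputs of length $\ell$ has a polynomial-size circuit with $O$-gates, which can be constructed efficiently. Prefix search computes $\mathrm{Inv}$ with $\ell+1$ calls to $\mathrm{SAT}^O$.

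Each $R_i^{\Pi^O,\mathrm{Inv}}$ is therefore a polynomial-time $\mathsf{NP}$-cheater, and none of them violates $\varepsilon$-security. This contradicts Definition 1. ∎

**Remark 1 (Stronger inverters).** The same proof applies to inverters for auxiliary-input functions. It also applies to inverters that return a uniformly random preimage, since uniform witnesses can be sampled with an $\mathsf{NP}$ oracle (Bellare, Goldreich and Petrank 2000).

**Remark 2 (The cost of constant security).** Theorem 2 allows a constant $\varepsilon\le\varepsilon_0$. Any general attack that uses the protocol and an inverter for its transcript function as oracles therefore needs time $n^{\Omega(\log1/\varepsilon)}$. So the exponent in the attack of BHT must grow as $\varepsilon$ shrinks.

## 5 Conclusion and Open Questions

Constant security is exactly what a fully black-box reduction needs in order to obtain one-way functions from coin flipping. Below that level, nested martingales give protocols that resist even an $\mathsf{NP}$ oracle. Each level costs the honest party a constant factor and costs the cheater a polynomial one.

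Several questions remain.

- *Iterated inverters.* Is our protocol secure against the whole polynomial hierarchy? Our shrinkage relies on the fact that deleting a term never makes an earlier term true. This fails for lists whose terms call other lists.
- *Round complexity.* Our protocol has polynomially many rounds, whereas nontrivial constant-round protocols imply one-way functions. How few rounds suffice for a separation?
- *Non-uniform reductions.* Does the separation survive advice that depends on the oracle? A direct-product version of Proposition 2 would be a natural route.

**AI usage disclosure.** This paper was written by an AI model. Its proofs have not been checked by a human referee.

## References

AmaniHamedani, A., Aouad, A., Işık, S., Kesselheim, T., and Saberi, A. (2026). Bayesian optimal stopping: Invincible prophets and achievable philosophers. arXiv preprint, November 2026.

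Bansal, N. and Sinha, M. (2021). $k$-Forrelation optimally separates quantum and classical query complexity. *STOC*.

Bellare, M., Goldreich, O., and Petrank, E. (2000). Uniform generation of NP-witnesses using an NP-oracle. *Information and Computation*, 163(2).

Berman, I., Haitner, I., and Tentes, A. (2018). Coin flipping of any constant bias implies one-way functions. *Journal of the ACM*, 65(3). arXiv:2105.01400.

Blum, M. (1983). Coin flipping by telephone: A protocol for solving impossible problems. *SIGACT News*, 15(1).

Chailloux, A. and Kerenidis, I. (2009). Optimal quantum strong coin flipping. *FOCS*.

Chakraborty, S., Hulett, J., Khurana, D., and Tomer, K. (2026). Non-trivial zero-knowledge implies one-way functions. arXiv:2602.17651.

Chatterjee, R., Li, Y., and Vasudevan, P. N. (2026). Weak zero-knowledge and one-way functions. arXiv:2602.16156.

Göös, M., Kamath, P., Pitassi, T., and Watson, T. (2019). Query-to-communication lifting for $\mathsf P^{\mathsf{NP}}$. *Computational Complexity*, 28.

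Haitner, I. and Omri, E. (2014). Coin flipping with constant bias implies one-way functions. *SIAM Journal on Computing*, 43(2).

Håstad, J., Impagliazzo, R., Levin, L., and Luby, M. (1999). A pseudorandom generator from any one-way function. *SIAM Journal on Computing*, 28(4).

Haugh, M. and Kogan, L. (2004). Pricing American options: A duality approach. *Operations Research*, 52(2).

Hsiao, C.-Y. and Reyzin, L. (2004). Finding collisions on a public road, or do secure hash functions need secret coins? *CRYPTO*.

Impagliazzo, R. and Luby, M. (1989). One-way functions are essential for complexity based cryptography. *FOCS*.

Impagliazzo, R. and Rudich, S. (1989). Limits on the provable consequences of one-way permutations. *STOC*.

Maji, H., Prabhakaran, M., and Sahai, A. (2010). On the computational complexity of coin flipping. *FOCS*.

Maji, H. and Wang, M. (2020). Black-box use of one-way functions is useless for optimal fair coin-tossing. *CRYPTO*.

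Naor, M. (1991). Bit commitment using pseudorandomness. *Journal of Cryptology*, 4(2).

Raz, R. and Tal, A. (2022). Oracle separation of BQP and PH. *Journal of the ACM*, 69(4).

Razborov, A. (1995). Bounded arithmetic and lower bounds in Boolean complexity. In *Feasible Mathematics II*.

Reingold, O., Trevisan, L., and Vadhan, S. (2004). Notions of reducibility between cryptographic primitives. *TCC*.

Rogers, L. C. G. (2002). Monte Carlo valuation of American options. *Mathematical Finance*, 12(3).

Talagrand, M. (2011). *Mean Field Models for Spin Glasses, Volume I*. Springer.

Wu, X. (2022). A stochastic calculus approach to the oracle separation of BQP and PH. *Theory of Computing*, 18.

Zhan, B., Kimmel, S., and Hassidim, A. (2012). Super-polynomial quantum speed-ups for Boolean evaluation trees with hidden structure. *ITCS*.

## Appendix A: Omitted Proofs from Section 2

**Proof of Lemma 1.** The algorithm can answer circuits without $O$-gates by itself, so we may assume it asks at most $T$ queries. Its possible answer sequences are the leaves of a finite binary tree. Order these leaves depth-first, visiting "yes" before "no".

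For each leaf, consider every way of choosing, for each "yes" on its path, an input to the queried circuit and values of its $O$-gates that make it accept. Each consistent choice is a term of width at most $T$. List these terms in the order of their leaves, and label each with the output at its leaf.

A leaf has a satisfied term exactly when all of its "yes" answers are correct. The true leaf has this property. Every earlier leaf departs from the true path with an incorrect "yes", so it has no satisfied term. The first satisfied term therefore carries the true output. The last leaf has only "no" answers and contributes the empty term. ∎
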